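\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\um}{\underline m}
\newcommand{\om}{\overline m}

\begin{document}

\title{On projections of non-homogeneous four-corner Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $r_0=1$ and $0<r_n<r_{n-1}/2$, let $\K$ be the four-corner Cantor set whose $n$-th generation consists of $4^n$ squares of side $r_n$. We prove that $\K$ has positive Favard length if and only if $\sum 4^{-n}r_n^{-1}<\infty$. No regularity of the sequence is assumed. This solves a problem from Mattila's 2004 survey. The proof shows that a typical projection of the $N$-th generation has length comparable to the reciprocal of the $N$-th partial sum. It rests on splitting the density of a direction measure into a main term and an error term, as in the work of Iosevich, Mourgoglou and Senger.

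In the last section we determine which of these sets, with ratios at most $1/3$, have positive analytic capacity and zero Favard length, and we give a discrete version for sets of subset sums.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem of geometric measure theory is to decide whether a compact set $F\subset\R^2$ has positive Favard length
$$\Fav(F)=\int_{S^1}|p_\omega(F)|\,d\sigma(\omega).$$
Here $p_\omega(x)=x\cdot\omega$ and $\sigma$ is arc length. The answer is yes if $F$ has Hausdorff dimension greater than one (\cite{Mar54}), and more generally if $F$ carries a probability measure of finite $1$-energy (\cite{K68}, \cite{M90}). Sets of finite length are covered by the projection theorem of Besicovitch (\cite{B39}). Much less is known in between.

The standard examples in this range are the non-homogeneous Cantor sets of Garnett (\cite{G72}). The problem of determining which of them have positive Favard length is Problem 7 in Mattila's survey \cite{M04}. See also \cite[\S 6.6]{VE13} and the recent discussion in \cite[\S1.2]{CDD26}. The energy criterion gives positivity when $\sum 4^{-n}r_n^{-1}$ converges. In the other direction, Peres and Solomyak (\cite{PS02}) proved that the Favard length vanishes if $4^nr_n$ tends to infinity extremely slowly. For the self-similar set $r_n=4^{-n}$, Nazarov, Peres and Volberg (\cite{NPV10}) bounded the Favard length of the $N$-th generation by $N^{-1/6+o(1)}$, and Marshall (\cite{Ma25}) raised the exponent to $1/5$. See \cite{BLV14} for other self-similar sets. The closest result to ours is due to Chang, D\k{a}browski and Del Nin (\cite{CDD26}). They insert random rotations at every step of the construction and show, for $r_n\le r_{n-1}/3$, that divergence of the series then forces zero Favard length almost surely.

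Here we solve the original deterministic problem, for all sequences.

\begin{definition}
A sequence $(r_n)$ is \emph{admissible} if $r_0=1$ and $0<r_n<r_{n-1}/2$. Put $\K_0=[0,1]^2$, and obtain $\K_n$ by replacing each square of $\K_{n-1}$ with its four corner squares of side $r_n$. Set
$$\K=\bigcap_n\K_n,\qquad \theta_n=\frac1{4^nr_n},\qquad E_N=\sum_{n=0}^N\theta_n .$$
\end{definition}

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that, for every admissible sequence, every $N\ge0$ and every $\lambda\ge1$,
\begin{align}
\sigma\{\omega:\ |p_\omega(\K_N)|>\lambda/E_N\}&\le C\lambda^{-c},\label{upper}\\
\sigma\{\omega:\ |p_\omega(\K_N)|<1/(\lambda E_N)\}&\le C\lambda^{-1}.\label{lower}
\end{align}
In particular,
\begin{equation}\label{criterion}
\Fav(\K)>0\quad\text{if and only if}\quad\sum_{n=0}^\infty\frac1{4^nr_n}<\infty .
\end{equation}
\end{theorem}

\begin{remark}
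Estimate (\ref{lower}) is the classical energy bound, and (\ref{upper}) is the new assertion. Together they give (\ref{criterion}), because $|p_\omega(\K_N)|$ decreases to $|p_\omega(\K)|$.
\end{remark}

\begin{remark}
Our starting point is the method of Iosevich, Mourgoglou and Senger (\cite{IMS12}). They write the density of the slopes of chords between two pieces of a set as a main term plus an error. After integration in the slope $t$, the substitution $\xi=(s,ts)$ turns the error into the tail of an energy integral, which is small in dimension greater than one. Our sets have infinite energy. However, their squares of a given generation are translates of one another. Averaging over these translates replaces the natural measure by a difference measure, whose energy at high frequencies is much smaller. The decomposition then holds even when one endpoint of the chord is restricted to an arbitrary set defined by its late digits (Proposition \ref{mainterm}).
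\end{remark}

\begin{remark}
We use several other known ideas. Gaps reduce additive energy, as in \cite{DZ16} and \cite{CT21}; Lemma \ref{flat} is an elementary version without Ahlfors regularity. Freezing the direction on small pieces is the linearization of \cite{K84}. The stopping time on intervals of directions is in the spirit of \cite{B39}. The passage from tall stacks of squares to small projections follows \cite{NPV10}.
\end{remark}

\subsection{Sharpness of the results}
By (\ref{lower}), the scale $1/E_N$ in (\ref{upper}) is correct for every sequence. Integrating the two estimates gives $E_N^{-1}\lesssim\Fav(\K_N)\lesssim E_N^{-c}$. The upper bound cannot be replaced by $E_N^{-1}$, since Bateman and Volberg (\cite{BV10}) proved that $\Fav(\K_N)\gtrsim N^{-1}\log N$ when $r_n=4^{-n}$. Thus (\ref{upper}) fails for $c>1$. The exponent given by our proof is very small, and we expect that much more is true.

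\begin{conjecture}
Estimate (\ref{upper}) holds for every $c<1$, with $C$ depending only on $c$.
\end{conjecture}

\subsection{Structure of the paper}
Section \ref{proof} contains the proof of Theorem \ref{main}. Section \ref{connections} gives consequences for analytic capacity and for finite sets.

\section{Proof of Theorem \ref{main}}\label{proof}

By symmetry it suffices to treat the maps $\pi_t(x)=x_1+tx_2$ with $t\in[0,1]$. All exceptional sets are subsets of this interval. We use the maximum norm on $\R^2$ and write $e(u)=e^{2\pi iu}$. Constants in $\lesssim$ and $\approx$ are absolute unless a subscript says otherwise. Indices of generations are called \emph{levels}.

Put $h_n=r_{n-1}-r_n$. Each $x\in\K$ is a sum $\sum_{n\ge1}h_n\epsilon_n$ with digits $\epsilon_n\in\{0,1\}^2$. Let $[x]_n$ be the $n$-th partial sum, and write $x\sim_ny$ if $[x]_n=[y]_n$. For independent uniform digits, let $\mu_{a,n}$ be the law of $\sum_{a<l\le n}h_l\epsilon_l$. Put $\mu_a=\mu_{a,\infty}$ and $\mu=\mu_0$. Define
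$$E(a,n)=\sum_{a\le l\le n}\theta_l,\qquad L_t(a,n)=4^a|\pi_t(\K_n\cap[0,r_a]^2)| .$$
Then $L_t(a,n)$ increases with $a$. The product $L_t(a,n)E(a,n)$ equals the product $L_t(0,n-a)E(0,n-a)$ formed from the admissible sequence $(r_{a+l}/r_a)_{l\ge0}$. We shall prove by induction on $N$, for all sequences at once, that
\begin{equation}\label{goal}
|\{t:\ L_t(0,N)E(0,N)>X^A\}|\le1/X\qquad\text{for all }X\ge X_0,
\end{equation}
where $A$ and $X_0$ are absolute. This implies (\ref{upper}).

An interval of length $O(r_{l-1})$ meets $O(1)$ rows, or columns, of $\K_l$. Hence
\begin{equation}\label{balls}
\mu(B(p,Cr_{l-1}))\lesssim_C4^{-l},\qquad
\mu\times\mu\{x\not\sim_jy,\ |x-y|\le Cr_{l-1}\}\lesssim_C4^{-l}2^{j-l}\quad(l\ge j).
\end{equation}
For the second bound, note that $x$ lies within $Cr_{l-1}$ of the boundary of its square of level $j$. We also have
\begin{equation}\label{transv}
\delta^{-1}|\{t\in[0,1]:|\pi_tz|\le\delta\}|\lesssim(|z|+\delta)^{-1}.
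\end{equation}

Let $\kappa_\delta=\delta^{-1}1_{[-\delta/2,\delta/2]}$ and $\tau_\delta=\kappa_\delta*\kappa_\delta$. For $a\le j$ put
$$S_t(a,\delta)=\iint_{x\sim_ay}\tau_\delta(\pi_t(x-y))\,d\mu(x)d\mu(y)=4^{-a}\|\pi_t\mu_a*\kappa_\delta\|_2^2,$$
$$D_t(a,j,\delta)=S_t(a,\delta)-S_t(j,\delta).$$
As a function of $t$, $D_t$ is a weighted density of the slopes of the chords with $x\sim_ay$ and $x\not\sim_jy$. By (\ref{balls}) and (\ref{transv}),
\begin{equation}\label{energy}
\int_0^1S_t(a,\delta)\,dt\lesssim\mathcal E(a,\delta):=\sum_{l\ge a}\frac{4^{-l}}{\max(r_l,\delta)} .
\end{equation}
Let $\delta_n$ be the power of two in $(r_n/2,r_n]$, so that $\mathcal E(a,\delta_n)\lesssim E(a,n)$. Cauchy--Schwarz gives $1\le2L_t(0,N)S_t(0,\delta_N)$, and (\ref{lower}) follows from (\ref{energy}).

The plan for (\ref{goal}) is as follows. After two preliminary lemmas we split the slope density into a main term and an error. We use this splitting first to find many chords in most directions, and then to show that these chords create many points on heavy tubes. Such points have a small projection, and iteration completes the induction.

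\subsection{Regular levels and the difference measure}
The sequence $\theta_n$ may oscillate wildly, so we measure the distance between levels in a way adapted to it. Fix a finite interval $W$ of levels. For $m,l\in W$ let
$$\beta_m(l)=\sum_i\min(\theta_i/\theta_m,1),$$
where $i$ runs over the levels between $m$ and $l$, inclusive. For $b\ge1$, let $m[b]$ be the first level $l\ge m$ with $\beta_m(l)\ge b$, or the right endpoint of $W$ if there is none. Define $m[-b]$ in the same way on the left. Call $m$ \emph{$\Lambda$-regular in $W$}, where $\Lambda\ge1$, if $\theta_l\le\Lambda\theta_m\beta_m(l)^2$ for all $l\in W$. Since $\beta_m(l)\le|l-m|+1$, such a level satisfies
\begin{equation}\label{regular}
E(m[-b],m[b])\lesssim\Lambda b^3\theta_m,\qquad\sum_{l\in W}2^{-|l-m|}\theta_l\lesssim\Lambda\theta_m .
\end{equation}

\begin{lemma}\label{most}
The sum of $\theta_m$ over the levels that are not $\Lambda$-regular in $W$ is $\lesssim\Lambda^{-1}\sum_{l\in W}\theta_l$.
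\end{lemma}

\begin{proof}
Fix $l$ and $i\ge0$. Consider the levels $m$ that violate the condition at $l$ and satisfy $2^{-i-1}\le\Lambda\theta_m/\theta_l<2^{-i}$. Each has $\beta_m(l)^2<2^{i+1}$. For the farthest one on a given side of $l$, $\beta_m(l)$ is at least half their number on that side. So there are $O(2^{i/2})$ of them, and they contribute $O(2^{-i/2}\theta_l/\Lambda)$. Sum over $i$ and $l$.
\end{proof}

Call $l$ a \emph{gap level} if $r_l\le0.3\,r_{l-1}$. At any other level $\theta_l<\frac56\theta_{l-1}$. Let $g(k,n)$ be the number of gap levels in $(k,n]$.

\begin{lemma}\label{flat}
There is an absolute $\gamma\in[\frac12,1)$ with the following property. If $k\le\min(l,n)$, and $x,x'$ with law $\mu_k$ and $y,y'$ with law $\mu_{k,n}$ are independent, then
$$\mathbb P(|x-y-x'+y'|\le r_l)\lesssim4^{k-l}\gamma^{g(k,\min(l,n))}.$$
\end{lemma}

\begin{proof}
We use the standard fact that a probability measure $\nu$ on $\R^d$, $d=1,2$, satisfies
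\begin{equation}\label{planch}
\nu\times\nu\{|p-p'|\le C\rho\}\approx_C\rho^d\int_{|\xi|\le1/\rho}|\widehat\nu(\xi)|^2d\xi .
\end{equation}
Put $q=\min(l,n)$ and write $x-y-x'+y'=U+V$, where $U$ collects the digits in $(k,q]$. Then $|V|\le2r_q$, and $V$ falls in any given ball of radius $r_l$ with probability $O(4^{q-l})$. It remains to bound $\mathbb P(|U|\le3r_q)$.

Write $\K=\mathcal C\times\mathcal C$ and $\mu_{k,q}=\nu\times\nu$, and put $p_j=r_q\int_{|s|\le1/r_q}|\widehat\nu|^{2j}$. Then $\mathbb P(|U|\le3r_q)\approx p_2^2\le p_1p_3$ and $p_1\lesssim2^{k-q}$. The measure $\nu$ is symmetric about its centre, and its atoms are $r_q$-separated points of $\mathcal C$. So (\ref{planch}) gives
$$p_3\lesssim2^{k-q}\sup_v\mathbb P\big(\operatorname{dist}(v+u_1+u_2+u_3+u_4,\mathcal C)\le r_q\big),$$
with $u_i$ independent of law $\nu$.

Let $m\in(k,q-10]$ be a gap level. Condition on the digits up to level $m$, and let $v'$ be the resulting partial value of the sum. Each interval of level $m$ of $\mathcal C$ has a gap of length at least $\frac43r_m$ on one side. If all five points $v'+ir_m$, $0\le i\le4$, were within $r_m/10$ of $\mathcal C$, they would therefore be that close to one such interval, or to two at distance at most $1.2\,r_m$. They would then span at most $3.4\,r_m$, which is false. So some $v'+ir_m$ is at distance more than $r_m/10$ from $\mathcal C$. With probability $2^{-40}$, the next ten digits of $u_1,\dots,u_i$ are all $1$ and those of the other variables are all $0$. In that case the final sum is within $4\cdot2^{-10}r_m$ of $v'+ir_m$, hence farther than $r_q$ from $\mathcal C$. Using every tenth gap level, we bound the last probability by $O((1-2^{-40})^{g(k,q)/10})$.
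\end{proof}

\subsection{The main term and the error}
A \emph{$q$-tail set} is a measurable subset of $\K$ whose definition involves only the digits after level $q$.

\begin{proposition}\label{mainterm}
Let $P\ge1$, let $b$ be large in terms of $P$, and let $\vartheta>0$. Let $a\le j<q$, let $\delta\le r_q$ be a power of two, and suppose that
\begin{equation}\label{buffer}
\sum_{j<l\le q}\min(\theta_l/\vartheta,1)\ge b,\qquad\mathcal E(a,\delta)\le b^P\vartheta .
\end{equation}
Put $\Delta=\{(x,y)\in\K^2:x\sim_ay,\ x\not\sim_jy\}$. There is a function $M\ge0$ with
\begin{equation}\label{Mbound}
\int_0^1M(t)\,dt\lesssim E(a,j)+\sum_{j<l\le q}2^{j-l}\theta_l
\end{equation}
such that the following hold for all $t$ outside a set of measure $b^{-P}$.
\begin{enumerate}
\item[(i)] For every $q$-tail set $G$,
$$\Big|\iint_\Delta1_G(x)\tau_\delta(\pi_t(x-y))\,d\mu(x)d\mu(y)-M(t)\mu(G)\Big|\le b^{-P}\vartheta .$$
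\item[(ii)] $|D_t(a,j,\delta')-M(t)|\le b^{-P}\vartheta$ for every power of two $\delta'\in[\delta,r_q]$.
\item[(iii)] If $\delta=\delta_{N'}$ with $N'\ge q$, then
$$\mu\{y:\ |\pi_t(x-y)|\le2\delta\text{ for some }x\text{ with }(x,y)\in\Delta\}\lesssim(M(t)+\vartheta)L_t(q,N')+b^{-P}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Two auxiliary levels.} We have $\theta_l\le b^P\vartheta$ on $[a,q]$, and $\theta_l$ decreases geometrically between gap levels. So the gap levels contribute $\gtrsim_Pb/\log b$ to the sum in (\ref{buffer}). Hence, for some $i\ge0$, the number of gap levels in $(j,q]$ with $\theta_l\ge2^{-i-1}\vartheta$ is $\gtrsim_P2^{i/2}b/\log b$. Let $d$ be half this number, rounded down. Let $k$ be the $d$-th of these levels and $n$ the last. Then
$$d\ge b^{2/3},\qquad g(j,k)\ge d,\qquad g(k,n)\ge d,$$
and $\vartheta,\theta_k,\theta_n,\mathcal E(a,\delta)$ agree up to factors $d^{O_P(1)}$. In this proof $\lessapprox$ hides such factors.

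\emph{The decomposition.} Define
$$F_t(v)=\iint_\Delta\kappa_\delta\big(v-\pi_t(y-[x]_n)\big)\,d\mu(x)d\mu(y),$$
and let $M(t)$ be the mean of $F_t$ on $V=[-5r_n,5r_n]$. Then (\ref{Mbound}) follows from (\ref{balls}) and (\ref{transv}). We claim that, outside a set of measure $e^{-\sqrt b}$,
\begin{equation}\label{error}
\|F_t-M(t)\|_{L^2(V)}\le e^{-\sqrt b}\,2^{-n}\vartheta^{1/2}.
\end{equation}

Assume this for now. By (\ref{energy}) we may also discard the $t$ with $S_t(a,\delta)>b^{3P}\vartheta$. The integral in (i) equals $\int F_t\zeta$ with $\zeta=\pi_t(\mu_n|_G)*\kappa_\delta$. This function is supported in $V$, has integral $\mu(G)$, and satisfies $4^{-n}\|\zeta\|_2^2\le S_t(a,\delta)$. So (\ref{error}) gives (i). For (ii), write $\kappa_{\delta'}=\kappa_\delta*\nu$ with $\nu$ a symmetric probability measure on $[-\delta'/2,\delta'/2]$, and take $\zeta=\pi_t\mu_n*\kappa_{\delta'}*\nu$. For (iii), let $\zeta$ be $4^n$ times the indicator of the $\frac52\delta$-neighbourhood of $\pi_t(\operatorname{supp}\mu_n)$. Summing over the square of level $n$ that contains $x$ bounds the measure in question by $\int F_t\zeta$. Since $4^{-n}\|\zeta\|_2^2=\int\zeta\lesssim L_t(n,N')\le L_t(q,N')$, (iii) follows.

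We turn to (\ref{error}). Dilate by $1/r_k$, mark dilated measures with a tilde, and put $\varrho=r_n/r_k$. Let
$$f_t=\pi_t\tilde\mu_k*\kappa_{\delta/r_k},\qquad U_t(u)=\int f_t(u+\pi_tx)\,d\tilde\mu_{k,n}(x),$$
$$w_z=4^k\,\mu\times\mu\{(x,y)\in\Delta:[y]_k-[x]_k=r_kz\}.$$
Then $F_t(r_kv)=\theta_k\sum_zw_zU_t(v-\pi_tz)$. For $|v|\le5\varrho$ only the $z$ with $|\pi_tz|\le4$ contribute. Let $\osc(\phi)^2$ be the mean of $|\phi(v)-\phi(v')|^2$ over $|v|,|v'|\le5\varrho$. Since $r_n=4^{-n}/\theta_n$, it suffices to show that
\begin{equation}\label{osc}
\osc\Big(\sum_zw_zU_t(\cdot-\pi_tz)\Big)\lessapprox\gamma^{d/8}\quad\text{outside a set of measure}\ \lessapprox\gamma^{d/8}.
\end{equation}

\emph{Energy integrals.} Put $\mathcal R(t)=\int|\widehat U_t(s)|^2\min(1,\varrho|s|)^2ds$. Then
\begin{equation}\label{shells}
\int_\R\|f_t\|_2^2\,\frac{dt}{(1+t^2)^2}\lessapprox1,\qquad\int_\R\mathcal R(t)\,\frac{dt}{(1+t^2)^2}\lessapprox\gamma^d .
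\end{equation}
To see this, substitute $\xi=(s,ts)$, so that $ds\,dt=d\xi/|s|$. The weight lets us replace $|s|$ by $|\xi|$. Consider a dyadic shell $|\xi|\approx r_k/\rho$ with $r_l<\rho\le r_{l-1}$ and $l>k$. By (\ref{planch}) it contributes $\lesssim4^{-l}(\theta_k\rho)^{-1}\min(1,\rho/\delta)^2$ to the first integral. These bounds sum to $O(\mathcal E(a,\delta)/\theta_k)$. In the second integral Lemma \ref{flat} gives the additional factor $\gamma^{g(k,\min(l,n))}\min(1,r_n/r_l)^2\le\gamma^d$. The region $|\xi|\le1$ contributes $O(1)$ and $O(\varrho^2)$, respectively.

For dyadic $R\ge1$ and a dyadic interval $I\subset[0,1]$ of length $1/R$, let $\mathcal Z_{R,I}$ be the set of $z$ with $R\le|z|<2R$ and $|\pi_tz|\le4$ for some $t\in I$. If $R\ge16$, such $z$ have $|z_2|\ge R/2$. Each $z$ belongs to $O(1)$ of these sets. For $z\in\mathcal Z_{R,I}$ split $f_t$ and $U_t$ into a low part, with frequencies $|s|\le R$, and the remaining high part. For $R<16$ we take the low part to be zero.

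\emph{High frequencies.} Let $G_{R,I}(t,v)=\sum_{z\in\mathcal Z_{R,I}}w_zf^{\rm high}_t(v-\pi_tz)$. Group the $z$ into unit cells $B$, of total weights $W_B$. Each row contains $O(1)$ of the cells that meet $\mathcal Z_{R,I}$. Multiply by $\varphi(R(t-t_I))$, where $t_I\in I$ and $\varphi$ is a Schwartz function with $|\varphi|\ge1$ on $[-1,1]$ and $\operatorname{supp}\widehat\varphi\subset[-1,1]$. For $R\ge16$, the part coming from a cell at height $z_2$ has Fourier support, in the variables $(s',s)$ dual to $(t,v)$, inside $\{|s'/s+z_2|\le3\}$. These sets have bounded overlap. For $R<16$ there are only $O(1)$ cells. In both cases
$$\int_I\|G_{R,I}(t,\cdot)\|_2^2\,dt\lesssim\sum_BW_B^2\int|\varphi(R(t-t_I))|^2\|f_t\|_2^2\,dt .$$
By Cauchy--Schwarz and (\ref{shells}),
\begin{equation}\label{high}
\sum_I\int_I\|G_{R,I}(t,\cdot)\|_2\,dt\lessapprox\Big(R^{-1}\sum_BW_B^2\Big)^{1/2},
\end{equation}
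where $W_B$ now counts all $z\in B$ with $R\le|z|<2R$.

Take $l\in(a,k]$ with $r_l\le Rr_k<r_{l-1}$. The relevant pairs $(x,y)$ lie in pairs of squares of level $l$ at distance $O(r_{l-1})$. By (\ref{balls}) these have total measure $O(4^{-l}2^{-(l-j)_+})$. On each pair of squares, $[y]_k-[x]_k$ is a translate of the difference of two independent variables of law $\mu_{l,k}$. Minkowski's inequality, (\ref{planch}) and Lemma \ref{flat} give
$$R^{-1}\sum_BW_B^2\lesssim R^{-1}4^{k-l}4^{-(l-j)_+}\gamma^{g(l,k)}=\frac{r_l}{Rr_k}\,\frac{\theta_l}{\theta_k}\,4^{-(l-j)_+}\gamma^{g(l,k)} .$$
Recall that $\theta_l$ decreases geometrically while $g(l,k)$ stays constant. So the sum of (\ref{high}) over $R$ is $\lessapprox\gamma^{d/2}$.

For $t\in I$, the corresponding part of the sum in (\ref{osc}) is $\int G_{R,I}(t,v+\pi_tx)\,d\tilde\mu_{k,n}(x)$. Testing against functions supported in $|v|\le5\varrho$ shows that its oscillation is $\lesssim\|G_{R,I}(t,\cdot)\|_2\,Q(t)^{1/2}$, where
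$$Q(t)=\varrho^{-1}\,\tilde\mu_{k,n}\times\tilde\mu_{k,n}\{|\pi_t(x-x')|\le10\varrho\}.$$
By (\ref{transv}), $\int_0^1Q\lesssim E(k,n)/\theta_k\lessapprox1$. Chebyshev's inequality now gives (\ref{osc}) for the high parts.

\emph{Low frequencies.} For fixed $u$, the bounded function $t\mapsto U_t^{\rm low}(u)$ has spectrum in $[-R,R]$. Any such function $\phi$ satisfies
$$\sup_I|\phi|^2\lesssim R\int|\phi(t)|^2(1+R|t-t_0|)^{-10}dt\qquad(t_0\in I).$$
Apply this to $U^{\rm low}_t(v-u)-U^{\rm low}_t(v'-u)$, integrate in $u$, and average over $v,v'$. For $z\in\mathcal Z_{R,I}$ the substitution $u=\pi_tz$ then gives
$$\int_I\osc\big(U^{\rm low}_t(\cdot-\pi_tz)\big)^2dt\lesssim R^{-1}\inf_I\mathcal R^*,$$
where $\mathcal R^*$ is the Hardy--Littlewood maximal function of $\mathcal R(t)(1+t^2)^{-2}$. By (\ref{shells}), $\mathcal R^*\le\gamma^{d/2}$ outside a set of measure $\lessapprox\gamma^{d/2}$. Over the remaining $t$, the oscillation of the sum of the low parts has integral
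$$\lesssim\gamma^{d/4}\sum_z\frac{w_z}{|z|}\lesssim\gamma^{d/4}\frac{E(a,k)}{\theta_k}\lessapprox\gamma^{d/4}.$$
This proves (\ref{osc}).
\end{proof}

\subsection{Chords in most directions}
We first reverse (\ref{energy}) on an arbitrary set of slopes.

\begin{lemma}\label{positive}
If $\eta>0$ is small enough, $\Theta\subset[0,1]$ has measure at least $\eta$, and $a\le a'$, then
$$\int_\Theta\min\big(S_t(a,\delta_{a'}),E(a,a')\big)\,dt\ge\eta^{26}E(a,a').$$
\end{lemma}

\begin{proof}
By Lemma \ref{most}, for some absolute $\Lambda_0$ the $\Lambda_0$-regular levels in $[a,a']$ carry at least half of $E(a,a')$. Fix such a level $m$. Put $b=1/\eta$, choose an integer $p$ with $2^p\approx b^6$, and let $\delta=2^{-p}\delta_m$ and $\ell=r_m/\delta\approx b^6$. For $j\le m$ define
$$V_t(j)=S_t(j,\delta)-S_t(j,2\delta)=4^{-j}\int|\widehat\mu_j(s,ts)|^2\,\frac{\sin^4\pi\delta s}{(\pi\delta s)^2}\,ds .$$
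We shall show that
\begin{equation}\label{band}
V_t(a)\gtrsim\ell^{-3}\theta_m\quad\text{outside a set of measure }\eta/2 .
\end{equation}
Different $m$ give different $\delta$. So the quantities $V_t(a)$, summed over $m$, are at most $S_t(a,2^{-p}\delta_{a'})\le2^pS_t(a,\delta_{a'})$. Hence (\ref{band}) bounds the integral in the lemma below by a constant multiple of $\eta^{25}E(a,a')$, as required.

Let $a_i=m[-2^ib]$. If $a_{i+1}<a_i$, then by (\ref{regular}) Proposition \ref{mainterm} applies to the levels $a_{i+1},a_i,m$, with $\vartheta=\theta_m$, $P=30$, and $2^ib-1$ in place of $b$. Part (ii) gives $|V_t(a_{i+1})-V_t(a_i)|\lesssim(2^ib)^{-30}\theta_m$ outside a set of measure $O((2^ib)^{-30})$. So it suffices to prove that $V_t(j)\gtrsim\ell^{-3}\theta_m$ for $j=a_0$, outside a set of measure $O(\eta^2)$.

Measure lengths in units of $r_m$. Let $w_z=4^{m-j}\mathbb P(y-y'=z)$, for independent $y,y'$ of law $\mu_{j,m}$. Then $w_0=1$, and each non-zero coordinate of a point $z$ with $w_z>0$ has modulus at least $1$. Counting as in (\ref{balls}) and using (\ref{regular}), we get
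\begin{equation}\label{weights}
\sup_{z'\in\R^2}\sum_z\frac{w_z}{1+|z-z'|}\lesssim\frac{E(j,m)}{\theta_m}\lesssim b^3,\qquad
\sum_{z_1\ne0}\frac{w_{(z_1,0)}}{|z_1|}\lesssim\sum_{j\le l\le m}2^{l-m}\frac{\theta_l}{\theta_m}\lesssim1 ,
\end{equation}
and the same on the other axis. Fix a smooth $\chi\ge0$ supported in $[\frac14,\frac12]$ with integral $1$, and consider the positive measure
$$d\nu(s)=\ell^{-1}\chi(s/\ell)\sum_zw_ze(s\pi_tz)\,ds .$$
Then $V_t(j)\gtrsim\ell\,\theta_m\int\prod_{l>m}\cos^2(\pi h_ls)\cos^2(\pi th_ls)\,d\nu(s)$.

Let $\mathcal A$ be the list of those numbers $h_l$ and $th_l$, $l>m$, that are at least $1/(2\ell)$. They all have $l\le m+\log_2\ell+2$. The product of the other cosines is $\gtrsim1$ on the support of $\nu$. With $\rho=1-\ell^{-3}$ we have
$$\prod_{\alpha\in\mathcal A}|\cos\pi\alpha s|\gtrsim\ell^{-2}\prod_{\alpha\in\mathcal A}|1+e(\alpha s)|\ge\ell^{-2}\Big(\prod_{\alpha\in\mathcal A}|1+\rho e(\alpha s)|-O\Big(\frac{\log\ell}\ell\Big)\Big).$$
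Now $\log|1+\rho e(u)|=\sum_{n\ge1}(-1)^{n+1}n^{-1}\rho^n\cos2\pi nu$. By Jensen's inequality, the desired bound therefore holds whenever
\begin{equation}\label{jensen}
\nu(\R)\approx1\qquad\text{and}\qquad\sum_{\alpha\in\mathcal A}\sum_{n\ge1}\frac{\rho^n}n|\widehat\nu(n\alpha)|\lesssim1 .
\end{equation}

Put $\psi(u)=(1+|u|)^{-2}$. We have $n\alpha=\pi_tz'$ with $z'=(nh_l,0)$ or $z'=(0,nh_l)$, and
$$|\widehat\nu(\pi_tz')|\lesssim\sum_zw_z\psi(\ell\pi_t(z-z')),\qquad|\nu(\R)-1|\lesssim\sum_{z\ne0}w_z\psi(\ell\pi_tz).$$
First take the $z$ on the same axis as $z'$. Since $\ell\alpha\ge\frac12$, and $\sum_nn^{-1}\psi((n-u)/2)\lesssim1/|u|$ for $|u|\ge1$, (\ref{weights}) shows that they contribute $O((\ell\alpha)^{-2}+h_l)$ for each $\alpha$. This sums to $O(1)$. All other $z$ have $|z-z'|\ge1$, and $\int_0^1\psi(\ell\pi_tz)\,dt\lesssim(\ell|z|)^{-1}$ for $|z|\ge1$. By (\ref{weights}) their total contribution, together with $|\nu(\R)-1|$, has integral $O(b^3\ell^{-1}\log^2\ell)=O(\eta^2)$. So (\ref{jensen}) holds outside a set of measure $O(\eta^2)$.
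\end{proof}

From now on $X$ is large, and
$$\eta=X^{-2},\qquad\Lambda=\eta^{-30},\qquad Y=\Lambda^7,\qquad Z=Y^{45}.$$
We define the absolute constant $A$ by $X^A=Z^{14}$. We write $E=E(0,N)$ and $\delta=\delta_N$, and \emph{regular} means $\Lambda$-regular in $[0,N]$. The next lemma lets us cut $[0,N]$ at a regular level.

\begin{lemma}\label{cut}
If $l$ is regular and $a\le l$, then $D_t(a,l,\delta)\ge S_t(a,\delta_l)-2\Lambda^5\theta_l$ outside a set of measure $O(1/\Lambda)$.
\end{lemma}

\begin{proof}
Put $a_i=\max(a,l[-2^i\Lambda])$, $n_i=l[2^i\Lambda]$ and $\Phi_i=D_t(a_i,l,\delta_{n_i})-S_t(a_i,\delta_l)$. We need a lower bound for $\Phi_i$ when $i$ is large. By (\ref{energy}) and (\ref{regular}), $\Phi_0\ge-S_t(a_0,\delta_l)\ge-\Lambda^5\theta_l$ outside a set of measure $O(1/\Lambda)$. Moreover,
\begin{align*}
\Phi_{i+1}-\Phi_i={}&\big[D_t(a_{i+1},a_i,\delta_{n_{i+1}})-D_t(a_{i+1},a_i,\delta_l)\big]\\
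&+\big[D_t(a_i,l,\delta_{n_{i+1}})-D_t(a_i,l,\delta_{n_i})\big].
\end{align*}
The first bracket vanishes if $a_{i+1}=a_i$, and the second if $n_{i+1}=n_i$. Otherwise Proposition \ref{mainterm}(ii) applies, with $(j,q]=(a_i,l]$ or $(l,n_i]$ respectively, $\vartheta=\theta_l$, $b=2^i\Lambda-1$ and $P=5$. The errors and the exceptional sets are summable in $i$.
\end{proof}

We now sort the chords by length. For $1\le m\le N$ put $\um=\max(0,m-\lceil\log_2\Lambda\rceil)$ and
$$\mathcal P_m=\{(x,y):\ x\sim_{\um}y,\ \ r_m<|x_2-y_2|\le\min(r_{m-1},\Lambda r_m)\},$$
$$\phi_m(t,x)=\int1_{\mathcal P_m}(x,y)\,\tau_\delta(\pi_t(x-y))\,d\mu(y),\qquad\rho_m(t)=\int\phi_m(t,x)\,d\mu(x).$$
The sets $\mathcal P_m$ are disjoint, and $\int_0^1\rho_m\lesssim\theta_m$.

\begin{lemma}\label{chords}
Suppose that $\theta_N\le E/\Lambda^6$ and $|\Theta|\ge\eta$. Then
$$\sum_{m\ge1\ \mathrm{regular}}\ \int_\Theta\min(\rho_m(t),Y\theta_m)\,dt\ge E/Y .$$
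\end{lemma}

\begin{proof}
Select every $\lceil\Lambda^6\rceil$-th regular level, with the starting point chosen so that the selected $\theta_l$ sum to at most $E/\Lambda^6$. Together with $0$ and $N$ they cut $[0,N]$ into blocks $[a,l]$, each containing $O(\Lambda^6)$ regular levels. Apply Lemma \ref{positive} to $\Theta$ minus the exceptional set of Lemma \ref{cut}. This gives
\begin{equation}\label{block}
\int_\Theta\min\big(D_t(a,l,\delta),E(a,l)\big)\,dt\ge(\eta/2)^{26}E(a,l)-2\Lambda^5\theta_l .
\end{equation}
For $l=N$ we use $\int_0^1S_t(N,\delta)\,dt\lesssim\theta_N$ in place of Lemma \ref{cut}.

A pair that contributes to $D_t(a,l,\delta)$ has $|x-y|\le|x_2-y_2|+r_N$. We estimate contributions to $\int_0^1D_t\,dt$ by (\ref{balls}) and (\ref{transv}). The pairs with $|x_2-y_2|\le r_l$ contribute $\lesssim\sum_{l\le m\le N}2^{l-m}\theta_m\lesssim\Lambda\theta_l$. For $a<m\le l$, those with $r_m<|x_2-y_2|\le r_{m-1}$ contribute $O(\theta_m)$, of which $O(\theta_m/\Lambda)$ comes from outside $\mathcal P_m$.

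Discard the pairs that lie in no $\mathcal P_m$ with $a<m\le l$. Discard also the irregular $m$, and the regular $m$ with $\theta_m<E(a,l)/Y$. By Lemma \ref{most}, the total loss over all blocks is $O(E/\Lambda)$. For the remaining $m$ we have $\min(\rho_m,E(a,l))\le\min(\rho_m,Y\theta_m)$. Summing (\ref{block}) bounds the sum in the lemma below by $(\eta/2)^{26}E-O(E/\Lambda)\ge E/Y$.
\end{proof}

\subsection{Heavy tubes}
Put $T=E/Z^6$. Let $H_n$ be the set of $(t,x)\in[0,1]\times\K$ such that
\begin{equation}\label{heavy}
\mu\{y:\ y\sim_nx,\ |\pi_t(x-y)|\le\rho\}\ge T\rho\qquad\text{for some }\rho\ge r_N .
\end{equation}
The sets $H_n$ decrease with $n$, and the sections $H_n(t)$ are $n$-tail sets. For subsets of $[0,1]\times\K$, $|\cdot|$ denotes the measure $dt\,d\mu$.

\begin{proposition}\label{stacks}
Assume that (\ref{goal}) holds for all admissible sequences and all indices less than $N$. Let $X\ge X_0$, where $X_0$ is a sufficiently large absolute constant. If $\theta_l\le E/Z^{10}$ for all $l\le N$, then $\mu(H_0(t))\ge1/Z$ outside a set of measure $\eta$.
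\end{proposition}

\begin{proof}
Suppose that $\Theta=\{t:\mu(H_0(t))<1/Z\}$ has measure greater than $\eta$. Let $\mathcal M$ be the set of regular $m\ge1$ with
\begin{equation}\label{useful}
\int_\Theta\min(\rho_m,Y\theta_m)\,dt\ge\frac{\theta_m}{2Y},\qquad E(m,N)\ge\frac E{Y^2}.
\end{equation}
Lemma \ref{chords} and the bound $\int\rho_m\lesssim\theta_m$ give $\sum_{\mathcal M}\theta_m\gtrsim E/Y$. Fix $m\in\mathcal M$ and put $\om=m[Z]$. By (\ref{regular}) and (\ref{useful}), $\beta_m(N)\ge Z$. In Steps 1 and 2 we show that many chords in $\mathcal P_m$ start at points well outside $H_{\om}$. In Steps 3 and 4 we show that there is no room for so many chords.

\emph{Step 1: covering $H_{\om}$.} Put
$$P=A+40,\qquad b_i=Z^{10^i},\qquad n_i=m[b_i],\qquad N_i=m[b_i^P],\qquad\varepsilon_i=\delta_{N_i}.$$
Let $I$ be the least $i\ge0$ with $E(m,N_i)>T/Z$. By (\ref{useful}) it exists, and $N_i<N$ for $i<I$. Hence $\beta_m(N_i)\ge b_i^P$ for $i<I$, and $\beta_m(n_i)\ge b_i$ for $i\le I$. Since $\theta_l\ge\theta_{l-1}/2$ for all $l$, we have $E(\um,m)\lesssim\Lambda\theta_m$. Together with (\ref{regular}) this gives
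$$E(\um,N_i)\lesssim\Lambda b_i^{3P}\theta_m,\qquad E\le Z^7E(m,N_I)\lesssim Z^7\Lambda b_I^{3P}\theta_m .$$
These bounds verify (\ref{buffer}), with $\vartheta=\theta_m$ and exponent $4P$, in each use of Proposition \ref{mainterm} below.

For $i<I$, let $B_i$ be the set of $(t,x)$ for which one of the following holds:
\begin{enumerate}
\item[(a)] some $y\in\K$ has $y\sim_{n_i}x$, $y\not\sim_{n_{i+1}}x$ and $|\pi_t(x-y)|\le\varepsilon_i$;
\item[(b)] the inequality in (\ref{heavy}) holds with $n=n_i$ and some $\rho\ge\varepsilon_i$.
\end{enumerate}
Then $H_{n_i}\subset B_i\cup H_{n_{i+1}}$, and so
\begin{equation}\label{cover}
H_{\om}\subset B_0\cup\dots\cup B_{I-1}\cup H_{n_I}.
\end{equation}
Let $\mathcal J_i$ be the partition of $[0,1]$ into the longest dyadic intervals of length at most $\varepsilon_i/(\Lambda r_m)$. Enlarge $B_i$ by replacing, for each $x$, its section with the union of the intervals of $\mathcal J_i$ that meet it. Points of the enlarged set satisfy (a) with $2\varepsilon_i$ in place of $\varepsilon_i$, or (b) with $T/2$ in place of $T$. We claim that
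\begin{equation}\label{small}
|B_i|\lesssim\alpha_i:=b_i^{-1}+E(m,N_i)/T .
\end{equation}

For (a), apply Proposition \ref{mainterm}(iii) to the levels $n_i$, $n_{i+1}$ and $q=m[2b_{i+1}]$. By (\ref{Mbound}) and (\ref{regular}), $M(t)\le b_i^{32}\theta_m$ outside a set of measure $O(1/b_i)$. We have $E(q,N_i)\gtrsim b_i^P\theta_m$. So the induction hypothesis, with $b_i$ in place of $X$, gives $L_t(q,N_i)\lesssim b_i^{-40}/\theta_m$ outside a set of measure $1/b_i$. Thus (a) contributes $O(1/b_i)$.

For (b), let $f=\pi_t\mu_{n_i}*\kappa_{\varepsilon_i}$. The maximal function of $4^{-n_i}f$ is $\gtrsim T$ within $\varepsilon_i/2$ of $\pi_t(x-[x]_{n_i})$. By the $L^2$ maximal theorem, such $x$ have measure $\lesssim4^{-n_i}\|f\|_2^2/T=S_t(n_i,\varepsilon_i)/T$. Now (\ref{energy}) completes the proof of (\ref{small}).

By (\ref{regular}), the numbers $E(m,N_i)$, $i<I$, at least double at each step. They do not exceed $T/Z$. Therefore
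\begin{equation}\label{alphas}
\sum_{i<I}\alpha_i^{1/2}\lesssim Z^{-1/2},\qquad\sum_{i<I}\alpha_i^{1/6}\lesssim Z^{-1/6}.
\end{equation}
For $i<I$, let $G_i$ be the set of $(t,x)$ such that the section of $B_i$ at $x$ has density greater than $\alpha_i^{1/2}$ in some dyadic interval containing $t$. Let $G_I$ consist of $H_{n_I}$ and all $(t,x)$ such that the section of $H_{n_I}$ at $x$ has density greater than $1-Z^{-1/3}$ in such an interval. Passing to maximal intervals, and using the definition of $\Theta$ when $i=I$, we obtain
\begin{equation}\label{Gsmall}
|G_i\cap(\Theta\times\K)|\lesssim\sigma_i,\qquad\text{where }\sigma_i=\alpha_i^{1/2}\ (i<I),\quad\sigma_I=Z^{-1/3}.
\end{equation}
Each $G_i(t)$ is an $n_i$-tail set. For $i<I$ it is constant in $t$ on the intervals of $\mathcal J_i$.

Let $\Omega_m$ be the complement of $\bigcup_{i\le I}G_i$. By (\ref{cover}) it is disjoint from $H_{\om}$. By (\ref{cover}) and (\ref{alphas}), if $(t,x)\in\Omega_m$ and $J\subset[0,1]$ is a dyadic interval containing $t$, then
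\begin{equation}\label{dense}
|\{t'\in J:(t',x)\notin H_{\om}\}|\ge\tfrac12Z^{-1/3}|J| .
\end{equation}

\emph{Step 2: many chords start in $\Omega_m$.} We show that
\begin{equation}\label{survive}
\iint_{\Omega_m}\phi_m\,dt\,d\mu\ge\frac{\theta_m}{4Y}.
\end{equation}
For $i\le I$ apply Proposition \ref{mainterm}(i) to the levels $\um,m,n_i$. Use the width $\delta'=4\varepsilon_i$ if $i<I$, and $\delta'=\delta$ if $i=I$. Here $\mathcal P_m\subset\Delta$ and $\int M\lesssim\Lambda\theta_m$. By (\ref{Gsmall}), for $t\in\Theta$ outside a set of measure $O(\sigma_i^{1/3})$ we have $M(t)\le\Lambda\theta_m\sigma_i^{-1/3}$ and $\mu(G_i(t))\le\sigma_i^{2/3}$, and hence
\begin{equation}\label{coarse}
\iint_{\mathcal P_m}1_{G_i(t)}(x)\,\tau_{\delta'}(\pi_t(x-y))\,d\mu(x)d\mu(y)\lesssim\Lambda\sigma_i^{1/3}\theta_m .
\end{equation}

For $i<I$ we must return to the width $\delta$. Let $J\in\mathcal J_i$ contain a point $t_0$ where (\ref{coarse}) holds, and let $(x,y)\in\mathcal P_m$. The integral $\int_J\tau_\delta(\pi_t(x-y))\,dt$ is at most $1/r_m$, and it vanishes unless $|\pi_{t_0}(x-y)|\le2\varepsilon_i$. So it is $\lesssim\Lambda|J|\tau_{\delta'}(\pi_{t_0}(x-y))$. Also $G_i(t)=G_i(t_0)$ on $J$.

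Now sum over $J$ and $i$. Since $\sum\sigma_i^{1/3}\lesssim Z^{-1/9}=Y^{-5}$, there is a set $\Theta'\subset\Theta$ with $|\Theta\setminus\Theta'|\lesssim Y^{-5}$ such that $\phi_m$ has integral $O(\Lambda^2Y^{-5}\theta_m)$ over $(\Theta'\times\K)\setminus\Omega_m$. By (\ref{useful}), its integral over $\Theta'\times\K$ is at least $\theta_m/(2Y)-O(Y^{-4}\theta_m)$. This proves (\ref{survive}).

\emph{Step 3: a stopping time in the slope.} Fix $x$ and put $T'=3\Lambda T$. Given an interval $J$ and $t_0\in J$, let $\rho=r_N+\Lambda r_m|J|$. The mean of $\phi_m(\cdot,x)$ over $J$ is at most
$$\min\Big(\frac1\delta,\frac1{r_m|J|}\Big)\,\mu\{y:\ y\sim_{\um}x,\ |\pi_{t_0}(x-y)|\le\rho\},$$
and the first factor is at most $3\Lambda/\rho$. So if this mean is at least $T'$, then $J\times\{x\}\subset H_{\um}$.

The mean over $[0,1]$ is at most $4\Lambda^2\theta_m<T'$. Take the maximal dyadic intervals on which the mean is at least $T'$. On each of them it is at most $2T'$, and outside them $\phi_m(\cdot,x)\le T'$. Apply (\ref{dense}) to those that meet the section of $\Omega_m$ at $x$, and integrate in $x$. We get
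\begin{equation}\label{stop}
\iint_{\Omega_m}\phi_m\le4Z^{1/3}T'\,|H_{\um}\setminus H_{\om}|+\iint_{H_{\om}^c}\min(\phi_m,T') .
\end{equation}

\emph{Step 4: summation.} A minimal subfamily of the intervals $[\um,\om]$, $m\in\mathcal M$, with the same union splits into two disjoint families. By (\ref{regular}), $E(\um,\om)\le Z^4\theta_m$. So there is $\mathcal M'\subset\mathcal M$ with disjoint intervals and $\sum_{\mathcal M'}\theta_m\gtrsim E/(YZ^4)$.

The sets $H_{\um}\setminus H_{\om}$, $m\in\mathcal M'$, are disjoint. For the last term of (\ref{stop}), fix $(t,x)$ and let $m$ be the first level in $\mathcal M'$ with $(t,x)\notin H_{\om}$, if there is one. The later levels $m'\in\mathcal M'$ count disjoint sets of points $y\sim_{\om}x$. Since (\ref{heavy}) fails for $n=\om$ and $\rho=r_N$, their values $\phi_{m'}(t,x)$ sum to at most $Tr_N/\delta\le2T$. Summing (\ref{survive}) and (\ref{stop}) over $\mathcal M'$ therefore gives
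$$\frac E{Y^2Z^4}\lesssim4Z^{1/3}T'+T'+2T\le ZT=\frac E{Z^5}.$$
This is false for large $X$, because $Z=Y^{45}$.
\end{proof}

\subsection{The induction}
Let $X\ge X_0$, and assume (\ref{goal}) for all indices less than $N$. If $\theta_l\ge E/Z^{13}$ for some $l\le N$, then for all $t$
$$L_t(0,N)\le2/\theta_l\le X^A/E .$$
This includes the case $N=0$.

Otherwise put $k=\lceil Z^2\rceil$, and choose successively $0=a_0<a_1<\dots<a_k$ with
$$\frac E{4k}\le E(a_{i-1},a_i)\le\frac E{2k}.$$
Then $E(a_k,N)\ge E/2$. After rescaling, Proposition \ref{stacks} applies to each window $[a_{i-1},a_i]$, with the threshold $T_i=E(a_{i-1},a_i)/Z^6$. For $t$ outside a set of measure $2\eta$, its conclusion holds for at least half of the windows.

Take such a window, and a square $Q$ of level $a_{i-1}$. Mark the squares of level $a_i$ in $Q$ that contain a heavy point for this window. They make up a proportion at least $1/Z$. The projection of each marked square lies in an interval $J$ with $\pi_t(\mu|_Q)(J)\ge T_i|J|/4$. So the marked squares together project to a set of measure at most $8\mu(Q)/T_i$. Hence
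$$L_t(a_{i-1},N)\le\frac8{T_i}+\Big(1-\frac1Z\Big)L_t(a_i,N).$$
For the other windows we use $L_t(a_{i-1},N)\le L_t(a_i,N)$. The induction hypothesis, with $X^2$ in place of $X$, gives $L_t(a_k,N)\le2X^{2A}/E$ outside a set of measure $\eta$. Thus, outside a set of measure $3\eta\le1/X$,
$$L_t(0,N)\,E\le32k^2Z^6+2e^{-Z/2}X^{2A}\le Z^{14}=X^A .$$
This proves (\ref{goal}), and with it Theorem \ref{main}.

\section{Some connections with analytic capacity and with finite sets}\label{connections}

Vitushkin conjectured that a compact planar set has positive analytic capacity exactly when it has positive Favard length. Mattila (\cite{M86}) disproved this. Sets with positive analytic capacity and zero Favard length were constructed in \cite{JM88} and \cite{JM00}, and random ones in \cite{CDD26}. When $r_n\le r_{n-1}/3$, the set $\K$ has positive analytic capacity if and only if $\sum\theta_n^2<\infty$. See \cite{M96} and \cite{MTV03}, and \cite{CDD26} for this formulation. Combining that criterion with (\ref{criterion}) gives the following.

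\begin{theorem}
Suppose that $r_n\le r_{n-1}/3$ for all $n$. Then $\K$ has positive analytic capacity and zero Favard length if and only if $\sum\theta_n^2<\infty$ and $\sum\theta_n=\infty$. This happens, for example, when $r_n=(1+n/3)4^{-n}$.
\end{theorem}

Because the constants in Theorem \ref{main} do not depend on the sequence, it also has a finite form.

\begin{theorem}
Let $u_1,\dots,u_N$ be positive integers with $u_n>u_1+\dots+u_{n-1}$ for every $n$, and let $\Sigma$ be the set of their $2^N$ subset sums. For each $\epsilon>0$ and all $t\in[0,1]$ outside a set of measure $\epsilon$,
$$\#\{\lfloor x+ty\rfloor:\ x,y\in\Sigma\}\approx_\epsilon4^N\Big(1+\sum_{n=1}^N\frac{4^n}{u_n}\Big)^{-1}.$$
\end{theorem}

\begin{proof}
Put $s_n=\frac12+u_1+\dots+u_n$. Then $s_n>2s_{n-1}$ and $s_n\approx u_n$ for $n\ge1$. The numbers $r_n=s_{N-n}/s_N$ begin an admissible sequence, and $s_N\K_N=\Sigma\times\Sigma+[0,\frac12]^2$. The cardinality in question is comparable to $s_N|\pi_t(\K_N)|$, while $E_N=s_N4^{-N}\sum_{n=0}^N4^n/s_n$. Now apply (\ref{upper}) and (\ref{lower}).
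\end{proof}

\end{document}
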